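\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{fullpage}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\hs}{\hat{s}}
\newcommand{\hr}{\hat{r}}

\numberwithin{equation}{section}
\newtheorem{dummy}{dummy}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{lemma}[dummy]{Lemma}
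\newtheorem{definition}[dummy]{Definition}
\newtheorem{example}[dummy]{Example}

\begin{document}

\title{Hamiltonian Grassmannian Fibrations and the Action-Maslov Homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hamiltonian Grassmannian fibration is a fiber bundle whose fiber is a complex Grassmannian $\Gr(k,n)$ and whose structure group is the group of Hamiltonian diffeomorphisms.
\begin{enumerate}
\item[(i)] We prove that the rational cohomology ring of such a fibration has the same presentation as that of the Grassmann bundle of a vector bundle.
\item[(ii)] We determine the image of the rational homotopy of the Hamiltonian group in that of the monoid of homotopy self-equivalences of $\Gr(k,n)$. It is the rational homotopy of $SU(n)$.
\item[(iii)] We prove that Polterovich's action-Maslov homomorphism vanishes for every Grassmannian. Consequently the Calabi quasimorphisms of Entov and Polterovich descend from the universal cover to the Hamiltonian group. This was known for projective spaces and for $\Gr(2,4)$.
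\end{enumerate}
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Hamiltonian fibrations and linear fibrations}
Let $M=\Gr(k,n)$ be the Grassmannian of $k$-planes in $\bC^n$, with its $SU(n)$-invariant symplectic form. There are maps
$$
SU(n)\longrightarrow \Ham(M)\longrightarrow \hAut(M),
$$
where $\Ham(M)$ is the group of Hamiltonian diffeomorphisms and $\hAut(M)$ is the monoid of homotopy self-equivalences. Gromov \cite{Gr} proved that $\Ham(\bP^2)$ is homotopy equivalent to $PU(3)$. In higher dimensions there are lower bounds: the rational homotopy of $SU(n)$ injects into that of $\Ham(M)$, by Reznikov \cite{Re} for projective spaces and by K\k{e}dra-McDuff \cite[Proposition 4.8]{KM} in general. K\k{e}dra and McDuff detect these classes already in $\hAut(M)$.

It is natural to ask for the matching upper bound, that is, which fibrations with fiber $M$ can be Hamiltonian. There are many candidates. For example, the rational homotopy of $\hAut(\Gr(3,6))$ has total rank $23$, while that of $SU(6)$ has total rank $5$. The additive splitting of cohomology studied by Lalonde-McDuff \cite{LM} and K\k{e}dra \cite{Ke} excludes none of them, since it follows here from the hard Lefschetz theorem \cite{Bl}. McDuff's criterion for multiplicative splitting over $S^2$ \cite{Mc00} assumes the vanishing of Gromov-Witten invariants, and does not apply to $M$.

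\subsubsection{The action-Maslov homomorphism and Calabi quasimorphisms}
For a monotone symplectic manifold $X$, Polterovich \cite{Po} defined a homomorphism $I:\pi_1(\Ham(X))\to \bR$ which compares the action and the Maslov index of a Hamiltonian loop. Entov and Polterovich \cite{EP} constructed Calabi quasimorphisms on the universal cover of $\Ham(X)$ when the quantum homology of $X$ is semisimple, in particular when $X$ is a Grassmannian. These descend to $\Ham(X)$ if $I=0$. Descent was proved in \cite{EP} for projective spaces and for $S^2\times S^2$. McDuff \cite{Mc10} gave general criteria for the descent of asymptotic spectral invariants, and Branson \cite{Br} used her method to prove $I=0$ for products of projective spaces and for $\Gr(2,4)$. His argument requires the Seidel elements to have finite order, together with a weak form of generation of the cohomology by divisors. To our knowledge, the question has remained open for all other Grassmannians.

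\subsubsection{Holomorphic spheres in families}
We use holomorphic spheres of minimal area in the fibers of a fibration. Parametrized moduli spaces of this kind were studied by L\^e-Ono \cite{LO}. The use of the universal curve over a minimal moduli space as a source of homotopy theoretic obstructions goes back to McDuff \cite{Mc87}, and was recently developed by Smith-Ward \cite{SW}. Their examples depend on odd cohomology, which a Grassmannian does not have. We use instead a quadratic identity among the relations in the cohomology ring. It is a first order form of the fact that the spectral cover of quantum cohomology is defined by an ideal closed under the Poisson bracket \cite{HMT}.

\subsection{Summary of results}
Cohomology has rational coefficients. We write $l=n-k$, and denote by $\cS$ and $\cQ$ the tautological subbundle and quotient bundle on $M$.

\subsubsection{Linearity}
Let $E\to B$ be a Hamiltonian fibration with fiber $M$. We prove that the Chern classes of $\cS$ and $\cQ$ have extensions $s_i, r_j\in H^*(E)$ such that
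\begin{equation}\label{eqn:whitney}
(1+s_1+\cdots+s_k)(1+r_1+\cdots+r_l)=1+a_1+\cdots+a_n,\qquad a_m\in H^{2m}(B).
\end{equation}
These relations present $H^*(E)$ over $H^*(B)$. They are the relations of the Grassmann bundle of a vector bundle with Chern classes $a_1,\ldots,a_n$. The precise statement is Theorem \ref{thm:main}.

\subsubsection{Applications}
In Section \ref{sec:main} we deduce the following for all $k$ and $n$.
\begin{enumerate}
\item[(i)] The action-Maslov homomorphism of $M$ vanishes, and the Calabi quasimorphisms of \cite{EP} descend to $\Ham(M)$ (Corollary \ref{cor:descent}).
\item[(ii)] The groups $\pi_j(\Ham(M))\otimes\bQ$ and $\pi_j(SU(n))\otimes \bQ$ have the same image in $\pi_j(\hAut(M))\otimes\bQ$ for all $j\geq 1$ (Corollary \ref{cor:homotopy}).
\item[(iii)] Every Hamiltonian torus action on $M$ has the equivariant cohomology of a linear action (Corollary \ref{cor:torus}).
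\end{enumerate}
We make no claim about the kernel of the map in (ii), or about the Chern classes of the vertical tangent bundle beyond the first.

\subsubsection{The two obstructions}
In Section \ref{sec:presentations} we describe $H^*(E)$ as a deformation of $H^*(M)$. Its first nonlinear terms are polynomials $g$. In Section \ref{sec:roots} we give two conditions on $g$ which together imply that it can be removed by a change of generators. In Section \ref{sec:lines} we derive the first condition from the lines in the fibers. It leaves a single nonlinear deformation, parametrized by $H^2(B)$. In Section \ref{sec:sphere} we derive the second condition from the Seidel representation, and this excludes the remaining deformation.

\section{Grassmannian fibrations and their presentations}\label{sec:presentations}

From now on a class in $H^{2d}$ is said to have degree $d$. The indeterminate $\la$ has degree $1$, and a dot denotes the derivative in $\la$.

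\subsection{The cohomology of the Grassmannian}
Let $A=\bQ[s_1,\ldots,s_k,r_1,\ldots,r_l]$, where $\deg s_i=i$ and $\deg r_j=j$. Define
$$
s(\la)=\la^k+s_1\la^{k-1}+\cdots+s_k,\qquad r(\la)=\la^l+r_1\la^{l-1}+\cdots+r_l,
$$
and define $f_1,\ldots,f_n\in A$ by
$$
s(\la)r(\la)=\la^n+f_1\la^{n-1}+\cdots+f_n.
$$
The $f_i$ form a regular sequence, and $H^*(M)=A/(f_1,\ldots,f_n)$, with $s_i=c_i(\cS)$ and $r_j=c_j(\cQ)$. The roots of $s$ and $r$ are the Chern roots of $\cS^\vee$ and $\cQ^\vee$. We have $c_1(M)=-ns_1$, and we scale the symplectic form so that $[\omega]=c_1(M)$.

\subsection{Deformations of complete intersections}
Let $R=\bigoplus_{m\geq 0}R^m$ be a commutative graded $\bQ$-algebra with $R^0=\bQ$, and put $R^+=R^{>0}$. For a $\bQ$-algebra $C$ we write $C_R=R\otimes C$.

\begin{lemma}\label{lm:free}
Let $C$ be a polynomial ring on generators of positive degree. Let $\Phi_1,\ldots,\Phi_p\in C_R$ be homogeneous elements whose reductions $\phi_1,\ldots,\phi_p\in C$ modulo $R^+$ form a regular sequence. Then $C_R/(\Phi)$ is a free $R$-module, and the following hold.
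\begin{enumerate}
\item[(a)] $(\Phi)\cap R^+C_R=R^+(\Phi)$.
\item[(b)] Let $\{\ep_\nu\}$ be a basis of $R^m$ and let $\theta_\nu\in C$. If $\sum_\nu \ep_\nu\theta_\nu\in (\Phi)+R^{>m}C_R$, then $\theta_\nu\in(\phi)$ for all $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every relation among the $\phi_i$ is a combination of Koszul relations, so it lifts to a relation among the $\Phi_i$. This gives (a), which says that $\mathrm{Tor}_1^R(\bQ,W)=0$ for $W=C_R/(\Phi)$. Hence the graded module $W$ is free. Therefore $R^{\geq m}W/R^{>m}W=R^m\otimes C/(\phi)$, which gives (b).
\end{proof}

\subsection{Presentations}\label{sec:pres}
Let $E\to B$ be a Hamiltonian fibration with fiber $M$ over a closed, oriented, simply connected manifold. Put $R=H^{\even}(B)$. Since $M$ is a simply connected K\"ahler manifold, $H^*(E)\to H^*(M)$ is surjective \cite{Bl}. Choose extensions $s_i,r_j\in H^*(E)$ of the Chern classes. By the Leray-Hirsch theorem $H^{\even}(E)$ is a free $R$-module, and $A_R\to H^{\even}(E)$ is surjective.

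The classes $f_i$ vanish on the fiber. Hence there is a homogeneous $G(\la)\in R^+A_R[\la]$ of degree $n$ such that
\begin{equation}\label{eqn:F}
F(\la):=s(\la)r(\la)-\la^n-G(\la)=F_1\la^{n-1}+\cdots+F_n
\end{equation}
vanishes in $H^*(E)[\la]$. The map $A_R/(F_1,\ldots,F_n)\to H^{\even}(E)$ is a map of free graded $R$-modules and an isomorphism modulo $R^+$, so it is an isomorphism.

\begin{definition}
We call $(s,r,G)$ a \emph{presentation} of $E$. It is \emph{$m$-linear} if $G\in R[\la]+R^{\geq m}A_R[\la]$. In this case, given a basis $\{\ep_\nu\}$ of $R^m$, write the component of $G$ in $R^m\otimes A[\la]$ as $\sum_\nu\ep_\nu g_\nu$. The polynomials $g_\nu\in A[\la]$, homogeneous of degree $n-m$, are the \emph{leading terms}.
\end{definition}

Every presentation is $1$-linear. An $(n+1)$-linear presentation has $G\in R[\la]$, which is \eqref{eqn:whitney}.

\subsection{Removable polynomials}

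\begin{definition}
A homogeneous $g\in A[\la]$ of degree $d$ is \emph{removable} if
$$
g\in \bQ\la^d+\big(s(\la),r(\la),f_1,\ldots,f_{n-2}\big).
$$
\end{definition}

\begin{lemma}\label{lm:improve}
If $E$ has an $m$-linear presentation whose leading terms are removable, then it has an $(m+1)$-linear presentation.
\end{lemma}
\begin{proof}
Write $g_\nu=\kappa_\nu\la^{n-m}+\alpha_\nu r+\beta_\nu s+\sum_i\gamma_{\nu i}f_i$ with homogeneous coefficients and $\kappa_\nu\in\bQ$. Put
$$
\tilde s=s-\sum_\nu\ep_\nu\alpha_\nu,\qquad \tilde r=r-\sum_\nu\ep_\nu\beta_\nu.
$$
Since $\deg\alpha_\nu<k$ and $\deg\beta_\nu<l$, these are monic of degrees $k$ and $l$. Their coefficients again extend the Chern classes. In $H^*(E)$ we have $\ep_\nu f_i\in R^{>m}H^{\even}(E)$. Thus
$\tilde s\tilde r\in R[\la]+R^{>m}H^{\even}(E)[\la]$. Expressing the last term in the new generators gives the required presentation.
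\end{proof}

\section{Polynomials with common roots}\label{sec:roots}

This section is purely algebraic. Its result is Proposition \ref{prop:criterion}.

\subsection{One common root}\label{sec:one}
Let $C_1=A[t_1]/(s(t_1),r(t_1))$. Over $C_1$ we have
$$
s=(\la-t_1)s',\qquad r=(\la-t_1)r',
$$
where $s'$ and $r'$ are monic of degrees $k-1$ and $l-1$. The ring $C_1$ is the polynomial ring on $t_1$ and the coefficients of $s'$ and $r'$. Its subring $\bQ[t_1,f_1,\ldots,f_{n-2}]$ is also generated by $t_1$ and the coefficients of $s'r'$. So $C_1$ is free over this subring, with
$$
H':=C_1/(t_1,f_1,\ldots,f_{n-2})=H^*(\Gr(k-1,n-2)).
$$
Choose a graded space $V$ of polynomials in the coefficients of $s'$ which maps isomorphically onto the part of $H'$ of positive degree. Then
\begin{equation}\label{eqn:C1}
C_1/(f_1,\ldots,f_{n-2})=\bQ[t_1]\oplus V[t_1].
\end{equation}
Thus $g\mapsto g(t_1)$ identifies the polynomials of degree $d$, modulo the removable ones, with the degree $d$ part of $V[t_1]$.

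\begin{example}[projective spaces]\label{ex:projective}
If $k=1$ or $l=1$ then $V=0$, and every homogeneous $g$ is removable.
\end{example}

In the rest of this section we assume $k,l\geq 2$.

\subsection{Two common roots}
Let $C_2=C_1[t_2]/(s'(t_2),r'(t_2))$. Over $C_2$ we have
$$
s=(\la-t_1)(\la-t_2)s'',\qquad r=(\la-t_1)(\la-t_2)r''.
$$
The ring $C_2$ is the polynomial ring on $n-2$ variables, namely $t_1,t_2$ and the coefficients of $s''$ and $r''$. The involution which exchanges $t_1$ and $t_2$ fixes the image of $A$.

\begin{lemma}\label{lm:regular}
The sequences $f_1,\ldots,f_{n-2}$ and $f_1,\ldots,f_{n-3},t_1$ are regular in $C_2$.
\end{lemma}
\begin{proof}
Each has $n-2$ homogeneous terms, so it suffices to show that its only complex zero is the origin.

At a zero of the first sequence, $p=sr=\la^n+a\la+b$ is divisible by $(\la-t_1)^2(\la-t_2)^2$. Suppose $a\neq0$. Both $t_1$ and $t_2$ are roots of $np-\la\dot p=(n-1)a\la+nb$, so $t_1=t_2$. Then $\ddot p(t_1)=0$, so $t_1=0$ and $a=\dot p(0)=0$, a contradiction. Hence $a=0$. As $\la^n+b$ has a multiple root, $b=0$, and all the variables vanish.

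At a zero of the second sequence, $s'r'=\la^{n-2}+b$ has the multiple root $t_2$. Again $b=0$ and all the variables vanish.
\end{proof}

For $g=g(\la;s,r)\in A[\la]$ define $Dg\in C_2$ by
\begin{equation}\label{eqn:D}
Dg=\frac{d}{d\eta}\Big|_{\eta=0}\; g\Big(t_1;\ s-\eta\frac{s}{\la-t_2},\ r+\eta\frac{r}{\la-t_2}\Big).
\end{equation}
This variation moves the root $t_2$ of $s$ to $t_2+\eta$ and the root $t_2$ of $r$ to $t_2-\eta$. It keeps the common root $t_1$, and it preserves $sr$ to first order. Therefore $D$ factors through a derivation $C_1\to C_2$, with
$$
Dt_1=0,\qquad Df_i=0.
$$

\begin{lemma}\label{lm:injective}
The map $D:V[t_1]\to C_2/(f_1,\ldots,f_{n-3})$ is injective.
\end{lemma}
\begin{proof}
The map is $\bQ[t_1]$-linear, and $t_1$ is not a zero divisor in the target by Lemma \ref{lm:regular}. So it suffices to prove injectivity modulo $t_1$. We prove the stronger statement that
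$$
D:V\longrightarrow C_2/(t_1,f_1,\ldots,f_{n-2})=H'[t_2]/(s'(t_2),r'(t_2))
$$
is injective. Let $x_1,\ldots,x_{k-1}$ be the formal roots of $s'$. For $\phi\in H'[\la]$ put
$$
\tau(\phi)=\sum_i x_i\phi(x_i)\in H'.
$$
This is the coefficient of $\la^{-1}$ in the expansion of $\la\dot s'\phi/s'$ at infinity. It vanishes on multiples of $s'$. In $H'[\la]$ we have $s'r'=\la^{n-2}$, hence
$$
\la\dot s'r'=s'\big((n-2)r'-\la\dot r'\big).
$$
So $\tau$ also vanishes on multiples of $r'$, and it is defined on $H'[t_2]/(s'(t_2),r'(t_2))$.

A homogeneous $v\in V$ is a symmetric polynomial in the $x_i$, and $Dv$ is represented by a polynomial $\phi$ with $\phi(x_i)=\partial v/\partial x_i$. By Euler's formula $\tau(Dv)=(\deg v)\,v$ in $H'$. Since $\deg v>0$, this is nonzero if $v\neq0$.
\end{proof}

\subsection{Admissible polynomials and balanced polynomials}

\begin{definition}
A homogeneous $g\in A[\la]$ is \emph{admissible} if $Dg\in(f_1,\ldots,f_{n-2})C_2$.
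\end{definition}

Removable polynomials are admissible. There is one more example.

\begin{example}\label{ex:gstar}
Let $p_j\in A$ be the $j$-th power sum of the roots of $s$, and put
$$
g_*(\la)=\sum_{j=1}^{n-1}\frac{n-j}{j}\,p_j\,\la^{n-1-j}.
$$
Since $Dp_j=jt_2^{j-1}$, we have $Dg_*=h_{n-2}(t_1,t_1,t_2)$, where $h_d$ is the complete symmetric polynomial of degree $d$. The second divided difference of $sr$ at $(t_1,t_1,t_2)$ vanishes in $C_2$. That is,
$$
h_{n-2}(t_1,t_1,t_2)+\sum_{i=1}^{n-2}f_i\,h_{n-2-i}(t_1,t_1,t_2)=0.
$$
So $g_*$ is admissible of degree $n-1$.
\end{example}

The next definition makes sense for all $k$. Let $\mu_n$ be the set of $n$-th roots of unity. For a subset $K\subset\mu_n$ with $k$ elements, let $g_K\in\bC[\la]$ be the specialization of $g\in A[\la]$ at
$$
s_K=\prod_{x\in K}(\la-x),\qquad r_K=\prod_{x\in\mu_n\setminus K}(\la-x).
$$

\begin{definition}
A homogeneous $g\in A[\la]$ of degree $n-1$ is \emph{balanced} if
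$$
\Xi_g(K):=\sum_{x\in K}x\,g_K(x)
$$
does not depend on $K$.
\end{definition}

\begin{lemma}\label{lm:balanced}
Removable polynomials of degree $n-1$ are balanced. The polynomial $g_*$ is not balanced.
\end{lemma}
\begin{proof}
We have $\Xi_{\la^{n-1}}=k$. Since $s_Kr_K=\la^n-1$, the function $\Xi_g$ vanishes if $g$ is a multiple of $s$ or of some $f_i$ with $i\leq n-2$. Let $g=\alpha r$ with $\deg\alpha=k-1$. For $x\in K$ we have $x\,r_K(x)\dot s_K(x)=n$, so
$$
\Xi_g(K)=n\sum_{x\in K}\frac{\alpha_K(x)}{\dot s_K(x)}.
$$
This is $n$ times the coefficient of $\la^{k-1}$ in $\alpha$, which is a rational number. This proves the first assertion.

For $g_*$ we find, after symmetrizing in $j$ and $n-j$,
$$
\Xi_{g_*}(K)=\sum_{x,y\in K}\psi(x/y),\qquad \psi(\zeta)=\sum_{j=1}^{n-1}b_j\zeta^j,\qquad b_j=\frac{n^2}{2j(n-j)}-1.
$$
Here $\psi(\zeta)=\psi(\zeta^{-1})$ on $\mu_n$. For $2\leq k\leq n-2$, a function on the $2$-element subsets of an $n$-element set is determined by its sums over the $k$-element subsets \cite{Go}. So if $\Xi_{g_*}$ were constant, then $\psi$ would be constant on $\mu_n\setminus\{1\}$. By Fourier inversion we would have $b_1=\cdots=b_{n-1}$. But $b_1\neq b_2$, because $n\geq4$.
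\end{proof}

\begin{proposition}\label{prop:criterion}
Let $g$ be admissible of degree $d$. If $d\leq n-2$, or if $d=n-1$ and $g$ is balanced, then $g$ is removable.
\end{proposition}
\begin{proof}
Let $v\in V[t_1]$ be the component of $g(t_1)$ in \eqref{eqn:C1}. Then $Dv\in(f_1,\ldots,f_{n-2})$ and $\deg Dv=d-1$.

If $d\leq n-2$ then $Dv\in(f_1,\ldots,f_{n-3})$, so $v=0$ by Lemma \ref{lm:injective}.

If $d=n-1$ then $Dv$ is a rational multiple of $f_{n-2}$ modulo $(f_1,\ldots,f_{n-3})$. By Lemma \ref{lm:injective}, the admissible polynomials of degree $n-1$ modulo the removable ones form a space of dimension at most one. By Example \ref{ex:gstar} and Lemma \ref{lm:balanced}, this space is spanned by $g_*$, and a balanced polynomial has class zero in it.
\end{proof}

\section{Moduli of lines in the fibers}\label{sec:lines}

In this section $k,l\geq2$, the fibration $E\to B$ is smooth and as in Section \ref{sec:pres}, and $(s,r,G)$ is a presentation.

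\subsection{The universal line}
The generator $\ell\in H_2(M;\bZ)$ has minimal positive area. So for any compatible almost complex structure, the holomorphic spheres in class $\ell$ are simple and cannot bubble. The standard complex structure $J_0$ is regular, because $TM$ is globally generated. Trivialize $E$ over a ball around a point $b_0\in B$. Choose a generic family $(J_b)_{b\in B}$ of compatible almost complex structures on the fibers, with $J_b=J_0$ near $b_0$.

By transversality for simple curves and Gromov compactness \cite[Chapters 3 and 5]{MS}, \cite{LO}, the space $\cL$ of unparametrized holomorphic spheres of class $\ell$ in the fibers is a closed oriented manifold. It carries an oriented $S^2$-bundle and an evaluation map over $B$,
$$
\pi:\cU\to\cL,\qquad \ev:\cU\to E.
$$
Since $c_1(\ell)=n$, we have $\dim_\bR\cU=\dim_\bR E+2(n-2)$. So the Gysin map $\ev_*:H^*(\cU)\to H^*(E)$ lowers degrees by $n-2$. It is $H^*(E)$-linear. We omit $\ev^*$ from the notation.

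Let $z\in H^2(\cU)$ be the Euler class of the vertical tangent bundle of $\pi$. Every class on $\cU$ is uniquely of the form $a=a_0+a_1z$ with $a_0,a_1\in H^*(\cL)$, and $z^2\in H^*(\cL)$. Put $\partial a=2a_1$. On classes of even degree $\partial$ is $R$-linear, and
\begin{equation}\label{eqn:leibniz}
\partial(ab)=(\partial a)b+a(\partial b)-z(\partial a)(\partial b).
\end{equation}

\subsection{A quadratic identity}
Let $\cP=A[\hs_1,\ldots,\hs_k,\hr_1,\ldots,\hr_l,z]$ be a polynomial ring over $A$, with $\deg\hs_i=i-1$, $\deg\hr_j=j-1$ and $\deg z=1$. Put $\hs(\la)=\sum_i\hs_i\la^{k-i}$ and $\hr(\la)=\sum_j\hr_j\la^{l-j}$. There is a homomorphism of $A_R$-algebras
\begin{equation}\label{eqn:realize}
\cP_R\longrightarrow H^{\even}(\cU),\qquad \hs_i\mapsto\partial s_i,\quad \hr_j\mapsto\partial r_j,\quad z\mapsto z.
\end{equation}
For $\Phi\in A_R$, let $\nabla\Phi\in\cP_R$ be the derivative of $\Phi$ in the direction $(\hs,\hr)$. Define $\rho\Phi\in\cP_R$ by Taylor's formula
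$$
\Phi(s-z\hs,\ r-z\hr)=\Phi-z\nabla\Phi+z^2\rho\Phi.
$$
We apply $\nabla$ and $\rho$ to polynomials in $\la$ coefficientwise. By \eqref{eqn:F},
\begin{equation}\label{eqn:nablaF}
\nabla F=\hs r+s\hr-\nabla G,\qquad \rho F=\hs\hr-\rho G.
\end{equation}

\begin{lemma}\label{lm:quadratic}
The element
$$
\Omega=\nabla F(\la_1)\,\rho F(\la_2)-\nabla F(\la_2)\,\rho F(\la_1)\in\cP_R[\la_1,\la_2]
$$
maps to zero under \eqref{eqn:realize}.
\end{lemma}
\begin{proof}
The $R$-linear operator
$$
\nabla-z\rho:\ \Phi\longmapsto\frac{\Phi-\Phi(s-z\hs,r-z\hr)}{z}
$$
satisfies the product rule \eqref{eqn:leibniz}, and sends $s_i$ to $\hs_i$ and $r_j$ to $\hr_j$. So $\nabla\Phi-z\rho\Phi$ maps to $\partial\Phi$ for every $\Phi\in A_R$. Since $F(\la)$ vanishes on $E$, we get $\nabla F(\la)=z\,\rho F(\la)$ on $\cU$. Both terms of $\Omega$ therefore map to $z\,\rho F(\la_1)\,\rho F(\la_2)$.
\end{proof}

\subsection{The standard fiber}\label{sec:standard}
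The part $\cU_0$ of $\cU$ over $b_0$ is the variety of flags $\cS_-\subset\cS\subset\cS_+$ of dimensions $k-1,k,k+1$. The map $\pi$ forgets $\cS$, and $\ev$ remembers only $\cS$. Put
$$
x=c_1\big((\cS/\cS_-)^\vee\big),\qquad y=c_1\big((\cS_+/\cS)^\vee\big).
$$
Then $z=x-y$. The class $x+y$ and the polynomials $s/(\la-x)$ and $r/(\la-y)$ are pulled back by $\pi$. Hence $\partial x=1$ and $\partial y=-1$. Let $A^\sharp=A[x,y]/(s(x),r(y))$. The restriction of \eqref{eqn:realize} to $\cU_0$ is induced by the homomorphism
\begin{equation}\label{eqn:substitution}
\cP\longrightarrow A^\sharp,\qquad \hs\mapsto-\frac{s}{\la-x},\quad \hr\mapsto\frac{r}{\la-y},\quad z\mapsto x-y.
\end{equation}
Note that
\begin{equation}\label{eqn:exact}
\hs r+s\hr=z\,\hs\hr\qquad\text{in }A^\sharp[\la].
\end{equation}
This identity does not use the relations $f_i$.

The map $\ev:\cU_0\to M$ is the fiber product of the projective bundles of $\cS^\vee$ and $\cQ$. Its Gysin map is induced by the $A$-linear map
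$$
\La_0:A^\sharp\to A,\qquad \La_0(\phi)=\pm\sum_{s(x)=0}\ \sum_{r(y)=0}\frac{\phi(x,y)}{\dot s(x)\dot r(y)},
$$
where the sums run over formal roots and the sign depends only on $k$ and $l$. This is the torus localization formula, with one term for each of the $kl$ edges at a vertex of the moment graph of $M$. By Lagrange interpolation,
\begin{equation}\label{eqn:lagrange}
\La_0\Big(\phi\cdot\frac{s(\la)}{\la-x}\cdot\frac{r(\la)}{\la-y}\Big)\equiv\pm\phi(\la,\la)\pmod{s(\la),\,r(\la)}.
\end{equation}
We also write $\La_0$ for its composition with \eqref{eqn:substitution}.

\subsection{The obstruction from lines}

\begin{proposition}\label{prop:lines}
The leading terms of an $m$-linear presentation are admissible.
\end{proposition}
\begin{proof}
\emph{Step 1: a lift of the Gysin map.}
Let $\mathbf m$ be a monomial in the $\hs_i$, $\hr_j$ and $z$. Since $\cU$ is a product near $b_0$, the class $\ev_*(\mathbf m)$ restricts on the fiber to the class of $\La_0(\mathbf m)$. Choose a homogeneous lift $\La(\mathbf m)\in A_R$ of $\ev_*(\mathbf m)$. After subtracting a combination of the $F_i$, we may assume that $\La(\mathbf m)$ reduces to $\La_0(\mathbf m)\in A$ modulo $R^+$. Extend $\La$ to an $A_R[\la_1,\la_2]$-linear map
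$$
\La:\cP_R[\la_1,\la_2]\longrightarrow A_R[\la_1,\la_2].
$$
It lowers degrees by $n-2$, lifts $\ev_*$, and reduces to $\La_0$ modulo $R^+$.

\emph{Step 2: only $F_1,\ldots,F_{n-2}$ occur.}
Put $\xi_0=1$ and $\xi_1=-\hs_2-s_1$. Under \eqref{eqn:substitution}, $\xi_e$ maps to $x^e$. For $e=0,1$ define
$$
\Theta_e=\La(\xi_e\,\Omega)\in A_R[\la_1,\la_2].
$$
It is antisymmetric in $\la_1,\la_2$, and homogeneous of degree $e+(2n-3)-(n-2)=n-1+e$. Its coefficients lie in $(F_1,\ldots,F_n)$ by Lemma \ref{lm:quadratic}. They lie in $R^+A_R$ by \eqref{eqn:nablaF} and \eqref{eqn:exact}. By Lemma \ref{lm:free}(a), they lie in $R^+(F_1,\ldots,F_n)$.

The same is then true of the coefficients of the polynomial $\Theta_e/(\la_1-\la_2)$. These have degree at most $n-1$, and $R^+$ starts in degree $1$. Therefore
\begin{equation}\label{eqn:low}
\frac{\Theta_e}{\la_1-\la_2}\in(F_1,\ldots,F_{n-2})\,A_R[\la_1,\la_2].
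\end{equation}

\emph{Step 3: specialization to two common roots.}
Apply the homomorphism $A_R[\la_1,\la_2]\to(C_2)_R$ with $\la_i\mapsto t_i$. The factors $s(\la_i)$ and $r(\la_i)$ can be taken out of $\La$, and they map to zero. So by \eqref{eqn:nablaF} we may replace $\nabla F$ by $-\nabla G$ in $\Omega$.

Now $\nabla$ kills $R[\la]$, and the presentation is $m$-linear. Hence $\nabla G\equiv\sum_\nu\ep_\nu\nabla g_\nu$ modulo $R^{>m}$. Working modulo $R^{>m}$, we may therefore replace $\rho F$ by $\hs\hr$ and $\La$ by $\La_0$. By \eqref{eqn:substitution}, \eqref{eqn:lagrange} and \eqref{eqn:D}, the element
$$
\La_0\big(\xi_e\,\nabla g_\nu(\la_1)\,\hs(\la_2)\hr(\la_2)\big)
$$
maps to $t_2^e\,Dg_\nu$, up to a fixed sign. Put $\gamma_\nu=Dg_\nu$, and let $\bar\gamma_\nu$ be obtained from it by exchanging $t_1$ and $t_2$. Then the image of \eqref{eqn:low} is congruent modulo $R^{>m}$ to
$$
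\pm\sum_\nu\ep_\nu\,\theta_{\nu,e},\qquad \theta_{\nu,e}=\frac{t_2^e\gamma_\nu-t_1^e\bar\gamma_\nu}{t_1-t_2}\in C_2.
$$
By Lemma \ref{lm:regular}, we may apply Lemma \ref{lm:free}(b) to the images of $F_1,\ldots,F_{n-2}$ in $(C_2)_R$. It gives $\theta_{\nu,e}\in(f_1,\ldots,f_{n-2})C_2$. Finally $\gamma_\nu=t_1\theta_{\nu,0}-\theta_{\nu,1}$, so $g_\nu$ is admissible.
\end{proof}

\section{Fibrations over the sphere}\label{sec:sphere}

In this section $1\leq k\leq n-1$, and $P\to S^2$ is a Hamiltonian fibration with fiber $M$. Let $\ep\in H^2(P)$ be the pullback of the orientation class, so that $R=\bQ[\ep]/(\ep^2)$. Let $c$ be the first Chern class of the vertical tangent bundle. For $a\in H^*(M)$, we write $\ep a$ for the product of $\ep$ with any extension of $a$.

\subsection{Quantum cohomology of the total space}
Give $P$ a symplectic form which restricts to $\omega$ on the fibers and is large on the base. We use the following facts.
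\begin{enumerate}
\item[(Q1)] The genus zero three-point invariants of $P$ satisfy the divisor equation. They define an associative, commutative, graded product $\star$ on $H^*(P)\otimes\bQ[w^{\pm1}][[Q]]$, in which a class $\beta\in H_2(P;\bZ)$ has weight $w^{c(\beta)}Q^{\ep(\beta)}$. Here $\deg w=1$ and $\deg Q=2$, since $c_1(P)=c+2\ep$. Only classes with $\ep(\beta)\geq0$ contribute.
\item[(Q2)] At $Q=0$, restriction to the fiber is a ring homomorphism to the small quantum cohomology of $M$, with quantum parameter $q=w^n$.
\item[(Q3)] The operator $\Sigma$ on $H^*(M)[w^{\pm1}]$ defined by
$$
\int_M\Sigma(a)\,b=\sum_{\ep(\beta)=1}\langle\ep a,\ep b\rangle^P_\beta\,w^{c(\beta)}
$$
is quantum multiplication by an invertible element, the Seidel element.
\item[(Q4)] The small quantum cohomology of $M$ is presented by $s(\la)r(\la)=\la^n+(-1)^kq$.
\end{enumerate}
For (Q1)--(Q3) see \cite{Mc00}, which builds on \cite{Se, LMP}. For (Q4) see \cite{ST}.

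\subsection{The obstruction from sections}

\begin{proposition}\label{prop:sphere}
Let $(s,r,\ep g)$ be a presentation of $P$, and write $c=-ns_1+\alpha\ep$ with $\alpha\in\bQ$. Then $\Xi_g(K)=\alpha$ for every $K$. In particular, $g$ is balanced.
\end{proposition}
\begin{proof}
\emph{Step 1: a commutator identity.}
Expand the operators of quantum multiplication in powers of $Q$:
$$
c\,\star=Y_0+QY_1+\cdots,\qquad \ep\,\star=Z_0+QZ_1+\cdots.
$$
By the divisor equation, $Z_0$ is the cup product with $\ep$, and $Y_1=w\partial_wZ_1$. The two operators commute, so
\begin{equation}\label{eqn:commutator}
[Y_0,Z_1]+[w\partial_wZ_1,Z_0]=0.
\end{equation}
Choose a graded $R$-module isomorphism $H^*(P)=H^*(M)\oplus\ep H^*(M)$ compatible with restriction to the fiber. By (Q2), (Q3) and the divisor equation,
$$
Z_0=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
Y_0=\begin{pmatrix}L&0\\L_1&L\end{pmatrix},\qquad
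Z_1=\begin{pmatrix}X&\Sigma\\ *&*\end{pmatrix},
$$
where $L$ is quantum multiplication by $c_1(M)$. The upper left block of \eqref{eqn:commutator} reads
$$
\Sigma L_1=[L,X]+w\partial_w\Sigma.
$$
The operator $Z_1$ has degree $-1$, so $\Sigma$ has degree $0$. This means that $w\partial_w\Sigma=\Sigma\mu-\mu\Sigma$, where $\mu$ acts on $H^{2d}(M)$ by $d$. Since $\Sigma$ is invertible and commutes with $L$, we obtain
\begin{equation}\label{eqn:L1}
L_1=[L,\Sigma^{-1}X]+\mu-\Sigma^{-1}\mu\Sigma.
\end{equation}

\emph{Step 2: the eigenvalues of $c$ do not depend on $\ep$.}
Put $Q=0$, and specialize $w$ to a complex number with $w^n=(-1)^{k-1}$. By (Q4), the quantum cohomology of $M$ becomes a product of copies of $\bC$, indexed by the factorizations $s_Kr_K=\la^n-1$. The ring $(H^*(P;\bC),\star)$ is free over $\bC[\ep]/(\ep^2)$, and idempotents lift. So it is a product of copies of $\bC[\ep]/(\ep^2)$. Let $\chi_K$ be the projection to the factor indexed by $K$.

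Write the operator of multiplication by the corresponding idempotent as $e+\ep e_1$, where $e,e_1$ act on $H^*(M;\bC)$. The projector $e$ commutes with $L$ and $\Sigma$, so \eqref{eqn:L1} gives $\tr(eL_1)=0$. Idempotence gives $ee_1e=(1-e)e_1(1-e)=0$, so $\tr(e_1L)=0$. Hence
\begin{equation}\label{eqn:constant}
\chi_K(c)=\tr\big((e+\ep e_1)(L+\ep L_1)\big)=\tr(eL)\in\bC.
\end{equation}

\emph{Step 3: the eigenvalues in terms of $g$.}
At $Q=0$, quantum corrections are multiples of $q$, which has degree $n$. So products of degree less than $n$ are classical. The product $s_k\star r_l$ differs from $s_kr_l$ by a rational multiple of $q$, which is found by restricting to the fiber. After our specialization,
$$
\chi_K(s(\la))\,\chi_K(r(\la))=\la^n-1+\ep\,g_K(\la).
$$
The roots of $\chi_K(s(\la))$ are therefore $x-\ep\,x\,g_K(x)/n$ for $x\in K$. Their sum is $-\chi_K(s_1)$. So the coefficient of $\ep$ in $\chi_K(c)$ is $\alpha-\Xi_g(K)$. It vanishes by \eqref{eqn:constant}.
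\end{proof}

\section{Linearity and its applications}\label{sec:main}

\subsection{The cohomology of a Hamiltonian fibration}

\begin{theorem}\label{thm:main}
Let $1\leq k\leq n-1$. Let $E\to B$ be a Hamiltonian fibration with fiber $\Gr(k,n)$ over a connected CW complex with finite skeleta. There are classes $s_i\in H^{2i}(E)$, $r_j\in H^{2j}(E)$ and $a_m\in H^{2m}(B)$, with $s_i$ and $r_j$ restricting to $c_i(\cS)$ and $c_j(\cQ)$ on the fibers, such that
$$
H^*(E)=\frac{H^*(B)[s_1,\ldots,s_k,r_1,\ldots,r_l]}{(f_1-a_1,\ldots,f_n-a_n)}.
$$
The first Chern class of the vertical tangent bundle is $kr_1-ls_1$.
\end{theorem}
\begin{proof}
By the Leray-Hirsch theorem, it suffices to find extensions which satisfy \eqref{eqn:whitney} and the formula for the first Chern class. This statement is preserved by pullback. It involves only $H^{\leq2n}$, so we may replace $B$ by its $(2n+1)$-skeleton. Since $B\Ham(M)$ is simply connected, the fibration extends over the complex obtained by coning off the $1$-skeleton. A finite simply connected complex is a homotopy retract of a closed, oriented, simply connected manifold, namely the double of a regular neighborhood in a Euclidean space of large dimension. So we may assume that $B$ is such a manifold and that the fibration is smooth.

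Suppose that $E$ has an $m$-linear presentation, where $1\leq m\leq n$. We claim that its leading terms $g_\nu$ are removable. By Example \ref{ex:projective} we may assume $k,l\geq2$. The $g_\nu$ are admissible by Proposition \ref{prop:lines}. If $m\geq2$, the claim follows from Proposition \ref{prop:criterion}. If $m=1$, choose a basis of $H_2(B;\bQ)$ represented by spheres, and let $\{\ep_\nu\}$ be the dual basis. The pullback of $E$ to the $\nu$-th sphere has the presentation $(s,r,\ep g_\nu)$. So $g_\nu$ is balanced by Proposition \ref{prop:sphere}, and removable by Proposition \ref{prop:criterion}.

By Lemma \ref{lm:improve} and induction on $m$, there is a presentation with $G=\sum_m a_m\la^{n-m}\in R[\la]$. This is \eqref{eqn:whitney}.

The first Chern class of the vertical tangent bundle differs from $kr_1-ls_1$ by a class in $H^2(B)$, so we may compare them over $S^2$. There $s_1+r_1=\kappa\ep$ and $g=\kappa\la^{n-1}$ for some $\kappa\in\bQ$. Proposition \ref{prop:sphere} gives $c=-ns_1+k\kappa\ep=kr_1-ls_1$.
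\end{proof}

\subsection{The action-Maslov homomorphism}
Let $N=kl$. A loop $\gamma$ in $\Ham(M)$ defines a fibration $P_\gamma\to S^2$ by clutching. Its coupling class is the unique $u\in H^2(P_\gamma)$ which restricts to $[\omega]$ on the fibers and satisfies $u^{N+1}=0$. Up to a sign convention, the action-Maslov homomorphism is given by $u-c=I(\gamma)\ep$ \cite{Po}.

Each nonzero idempotent $e$ in the quantum homology of $M$ defines a spectral invariant $\mathsf c(e,\cdot)$ on the universal cover of $\Ham(M)$. The quasimorphisms of \cite{EP} are constant multiples of
$$
\bar{\mathsf c}_e(\phi)=\lim_{m\to\infty}\frac{\mathsf c(e,\phi^m)}{m},
$$
where $e$ is the unit of a summand which is a field.

\begin{corollary}\label{cor:descent}
For every loop $\gamma$ in $\Ham(\Gr(k,n))$, we have $H^*(P_\gamma)\cong H^*(\Gr(k,n))\otimes H^*(S^2)$ as rings, and $I(\gamma)=0$. The quasimorphisms $\bar{\mathsf c}_e$ descend to $\Ham(\Gr(k,n))$.
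\end{corollary}
\begin{proof}
By Theorem \ref{thm:main} we have $sr=\la^n+\kappa\ep\la^{n-1}$ and $c=kr_1-ls_1$. Replace $s(\la)$ and $r(\la)$ by $s(\la-\kappa\ep/n)$ and $r(\la-\kappa\ep/n)$. This leaves $kr_1-ls_1$ unchanged, and makes $sr=\la^n$. So the $s_i$ and $r_j$ generate a subring isomorphic to $H^*(M)$, which gives the splitting. This subring contains $c$. Hence $c^{N+1}=0$, so $c=u$ and $I(\gamma)=0$.

The deduction of descent is standard, and we recall it from \cite{EP, Mc10}. We have $\mathsf c(e,\gamma)=\nu(S(\gamma)*e)$, where $S(\gamma)$ is the Seidel element and $\nu$ is the valuation by symplectic action, which is subadditive. A section class $\beta$ contributes to $S(\gamma)$ a term of valuation $\pm u(\beta)$. For dimension reasons it contributes only if $|c(\beta)|\leq N$. Since $u=c$, we get $|\nu(S(\gamma))|\leq N$ for every $\gamma$. As $S(\gamma^{-1})=S(\gamma)^{-1}$, this gives $|\mathsf c(e,\gamma)-\nu(e)|\leq N$. Thus $\bar{\mathsf c}_e$ vanishes on the central subgroup $\pi_1(\Ham(M))$. A homogeneous quasimorphism is additive on commuting elements, so $\bar{\mathsf c}_e$ descends.
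\end{proof}

\subsection{Rational homotopy of the Hamiltonian group}

\begin{corollary}\label{cor:homotopy}
For $j\geq1$, the image of $\pi_j(\Ham(M))\otimes\bQ\to\pi_j(\hAut(M))\otimes\bQ$ equals the image of $\pi_j(SU(n))\otimes\bQ$. It has rank one for $j=3,5,\ldots,2n-1$, and is zero otherwise.
\end{corollary}
\begin{proof}
A Sullivan model of $M$ is $A\otimes\bigwedge(\eta_1,\ldots,\eta_n)$ with $d\eta_i=f_i$. The rational homotopy of $\hAut(M)$ is the homology of its complex of derivations \cite[Section 11]{Su}. In even degrees this consists of derivations of $H^*(M)$ of negative degree, and it vanishes \cite{Me}. In degree $2m-1$ it is a graded piece of the cokernel of the Jacobian matrix of the $f_i$, namely the degree $n-m$ part of
\begin{equation}\label{eqn:T1}
A[\la]/(s(\la),r(\la),f_1,\ldots,f_n).
\end{equation}
The class of a fibration over $S^{2m}$ is, up to sign, the class of the leading term of any presentation. For a Hamiltonian fibration it is a multiple of $\la^{n-m}$, by Theorem \ref{thm:main}.

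In the ring \eqref{eqn:C1}, the polynomial $\la^n+f_{n-1}\la+f_n$ has the double root $t_1$. So $f_{n-1}=-nt_1^{n-1}$ and $f_n=(n-1)t_1^n$ there. Hence \eqref{eqn:T1} is isomorphic to $\bQ[\la]/(\la^{n-1})\otimes H'$ as a graded $\bQ[\la]$-module. The class of $\la^{n-m}$ is thus zero for $m=1$ and nonzero for $2\leq m\leq n$. In the latter case a nonzero multiple is realized by the Grassmann bundle of an $SU(n)$-bundle on $S^{2m}$ with $c_m\neq0$.
\end{proof}

\begin{example}
For $\Gr(3,6)$, the Poincar\'e polynomial of \eqref{eqn:T1} is $(1+t+t^2+t^3+t^4)(1+t+2t^2+t^3+t^4)$. For $j=1,3,5,7,9,11$, the groups $\pi_j(\hAut(M))$ have ranks $5,6,5,4,2,1$. The images of $\pi_j(\Ham(M))$ in them have ranks $0,1,1,1,1,1$.
\end{example}

\subsection{Torus actions}

\begin{corollary}\label{cor:torus}
Let a compact torus $T$ act on $(M,\omega)$ by Hamiltonian diffeomorphisms. There are $\mathbf w_1,\ldots,\mathbf w_n\in H^2(BT)$ such that $H^*_T(M)$ is the quotient of $H^*(BT)\otimes A$ by the relation
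$$
s(\la)r(\la)=\prod_{i=1}^n(\la+\mathbf w_i).
$$
This is the equivariant cohomology of a linear action of a finite cover of $T$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} to the Borel construction. We get the relation $sr=p$ for a monic homogeneous $p\in H^*(BT)[\la]$. Let $\mathbb K$ be the fraction field of $H^*(BT)$. By the localization theorem, $\mathbb K\otimes_{H^*(BT)} H_T^*(M)\cong\mathbb K\otimes H^*(M^T)$, and all residue fields of this ring equal $\mathbb K$. Every choice of $k$ roots of $p$ in an algebraic closure of $\mathbb K$, counted with multiplicity, defines a point of this ring. So every sum of $k$ roots lies in $\mathbb K$. Since $1\leq k\leq n-1$, all differences of roots lie in $\mathbb K$, and hence so do all roots. They are integral over the polynomial ring $H^*(BT)$, so they belong to it. They have degree one because $p$ is homogeneous.
\end{proof}

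\begin{thebibliography}{LMP}

\bibitem[Bl]{Bl} A. Blanchard, \emph{Sur les vari\'et\'es analytiques complexes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{73} (1956).

\bibitem[Br]{Br} M. Branson, \emph{The action-Maslov homomorphism on monotone symplectic manifolds}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem[EP]{EP} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), no. 30.

\bibitem[Go]{Go} D. H. Gottlieb, \emph{A certain class of incidence matrices}, Proc. Amer. Math. Soc. \textbf{17} (1966).

\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem[HMT]{HMT} C. Hertling, Yu. Manin and C. Teleman, \emph{An update on semisimple quantum cohomology and $F$-manifolds}, Proc. Steklov Inst. Math. \textbf{264} (2009).

\bibitem[Ke]{Ke} J. K\k{e}dra, \emph{Restrictions on symplectic fibrations}, arXiv:math/0203232.

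\bibitem[KM]{KM} J. K\k{e}dra and D. McDuff, \emph{Homotopy properties of Hamiltonian group actions}, Geom. Topol. \textbf{9} (2005), arXiv:math/0404539.

\bibitem[LM]{LM} F. Lalonde and D. McDuff, \emph{Symplectic structures on fiber bundles}, Topology \textbf{42} (2003), arXiv:math/0010275.

\bibitem[LMP]{LMP} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. \textbf{135} (1999).

\bibitem[LO]{LO} H. V. L\^e and K. Ono, \emph{Parameterized Gromov-Witten invariants and topology of symplectomorphism groups}, Adv. Stud. Pure Math. \textbf{52} (2008).

\bibitem[Mc87]{Mc87} D. McDuff, \emph{Examples of symplectic structures}, Invent. Math. \textbf{89} (1987).

\bibitem[Mc00]{Mc00} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. \textbf{11} (2000), arXiv:math/9905092.

\bibitem[Mc10]{Mc10} D. McDuff, \emph{Monodromy in Hamiltonian Floer theory}, Comment. Math. Helv. \textbf{85} (2010).

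\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem[Me]{Me} W. Meier, \emph{Rational universal fibrations and flag manifolds}, Math. Ann. \textbf{258} (1982).

\bibitem[Po]{Po} L. Polterovich, \emph{Hamiltonian loops and Arnold's principle}, Amer. Math. Soc. Transl. Ser. 2 \textbf{180} (1997).

\bibitem[Re]{Re} A. Reznikov, \emph{Characteristic classes in symplectic topology}, Selecta Math. \textbf{3} (1997).

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[ST]{ST} B. Siebert and G. Tian, \emph{On quantum cohomology rings of Fano manifolds and a formula of Vafa and Intriligator}, Asian J. Math. \textbf{1} (1997).

\bibitem[SW]{SW} I. Smith and A. Ward, \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, arXiv:2611.05324.

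\bibitem[Su]{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977).

\end{thebibliography}

\end{document}
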